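\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\Mnq}{\mathcal{M}_{n,q}}
\newcommand{\Anq}{\mathcal{A}_{n,q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\lcm}{\operatorname{lcm}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Shifted correlations in every characteristic]{Shifted correlations over $\FF_q[T]$ with error exponent $3/4$ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

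\begin{abstract}
Let $\alpha,\beta$ be factorization functions on $\FF_q[T]$ and let $\Delta\ne0$ have degree less than $n$. We evaluate the sum of $\alpha(f)\overline{\beta(f+\Delta)}$ over monic $f$ of degree $n$ with an error $O_n(q^{n-\lfloor n/2\rfloor/2})$, with no further hypothesis on $\Delta$ or on $q$. We also prove in full the conjecture of Gorodetsky and Sawin on the first lower-order term of this sum, and show that its range $n\ge5$ is sharp. For the von Mangoldt and M\"obius functions our constants grow only exponentially with $n$. This gives the twin prime and two-point Chowla asymptotics with error $O(q^{(3/4+\varepsilon)n})$ over every finite field that is large in terms of $\varepsilon$.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $q$ is a power of an arbitrary prime $p$ and $n$ is a positive integer. We use the following notation.
\begin{itemize}
\item $\Anq$ is the set of polynomials of degree $n$ in $\FF_q[T]$, and $\Mnq$ is the subset of monic ones. The average over $f\in\Mnq$ is written $\EE$.
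\item Divisors, moduli and primes are monic, $|Q|=q^{\deg Q}$, and $\phi$ is the totient function.
\item $\Delta$ is a non-zero polynomial of degree $<n$, with $a_{\Delta,q}$ distinct roots in $\FF_q$.
\item $m=\lfloor n/2\rfloor$ and $h=\lceil n/2\rceil$, so that $n-m/2=(n+h)/2\le(3n+1)/4$.
\end{itemize}

Let $\Lambda$ and $\mu$ be the von Mangoldt and M\"obius functions of $\FF_q[T]$. The Hardy--Littlewood Conjecture asserts that $\EE\,\Lambda(f)\Lambda(f+\Delta)$ is close to
\[
\mathfrak S_{\Delta,q}=\prod_{P\mid\Delta}\Big(1+\frac1{|P|-1}\Big)\prod_{P\nmid\Delta}\Big(1-\frac1{(|P|-1)^2}\Big)
\]
when $q^n$ is large.

For fixed $n$, the average is $1+O_n(q^{-1/2})$ by work of Bender and Pollack \cite{BP}, Bary-Soroker \cite{BS} and Carmon \cite{Ca}. Gorodetsky and Sawin \cite[Thm.~1]{GS} reduced the error to $O_n(q^{-1})$ for constant $\Delta$ and $n\ge4$. For the average over $\Anq$, and for squarefree $\Delta$ of most degrees, they detected the term of order $1/q$ in $\mathfrak S_{\Delta,q}$, extending a result of Keating and Roditty-Gershon \cite{KRG}.

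For fixed $q$, Sawin and Shusterman \cite{SS} proved the conjecture with a power saving when $p$ is odd and $q>685090p^2$. Recently Gou, Wang and Xu \cite[Thm.~1.6]{GWX} treated every odd $q>10^{200}$, with an error $O_q(q^{23n/24})$ in the sum. In \S\ref{sec:app} we prove the following estimate, which applies in both regimes.

\begin{theorem}\label{thm:lambda}
For all $q$, $n$ and $\Delta$ we have, with an absolute implied constant,
\[
\sum_{f\in\Mnq}\Lambda(f)\Lambda(f+\Delta)=\mathfrak S_{\Delta,q}\,q^n+O\big(10^{10n}q^{n-m/2}\big).
\]
\end{theorem}

This is a power saving for every $q>10^{40}$, even or odd. The exponent is below $4/5$ for $q>10^{200}$, and it tends to $3/4$ as $q$ grows.

For the M\"obius function, a saving of $q^{1/2}$ is due to Carmon and Rudnick \cite{CR} and Carmon \cite{Ca}, and a saving of $q$ for constant shifts is \cite[Thm.~2]{GS}. For odd $p$ and $q$ large in terms of $p$, the paper \cite{SS} saves a power of $q^n$ whose exponent is inversely proportional to $p$. M\"obius correlations over large odd fields are also an ingredient of \cite{GWX}.

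\begin{theorem}\label{thm:mu}
For all $q$, $n$ and $\Delta$ we have, with an absolute implied constant,
\[
\sum_{f\in\Mnq}\mu(f)\mu(f+\Delta)=O\big(10^{10n}q^{n-m/2}\big).
\]
\end{theorem}

\subsection{Factorization functions and previous work}
The \emph{type} of $f=c\prod P_i^{e_i}$ is the multiset of pairs $(\deg P_i,e_i)$. A \emph{factorization function} is a function of the type \cite{Ro}. Squarefree types of degree $n$ are the cycle types of $S_n$, so a factorization function $\alpha$ defines a class function $\sum_{\lambda\vdash n}\hat\alpha_\lambda\chi_\lambda$. Put
\[
\Cov_{\mathcal M_q}(\alpha,\beta;n,\Delta)=\EE\,\alpha(f)\overline{\beta(f+\Delta)}-\EE\alpha\cdot\EE\overline\beta,
\]
and define $\Cov_{\mathcal A_q}$ in the same way using $\Anq$.

Andrade, Bary-Soroker and Rudnick \cite{ABR} bounded these covariances by $O(q^{-1/2})$. The main theorem of Gorodetsky and Sawin \cite[Thm.~3]{GS} states that
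\begin{equation}\label{eq:GS}
\Cov_{\mathcal A_q}(\alpha,\beta;n,\Delta)=\frac{(a_{\Delta,q}-1)\hat\alpha_{(n-1,1)}\overline{\hat\beta_{(n-1,1)}}}{q}+O_{n,\alpha,\beta}(q^{-3/2})
\end{equation}
if $n\ge5$, $\Delta$ is squarefree, and $\deg\Delta\notin\{n-4,n-3,n-2\}$. They conjectured \cite[Conj.~1]{GS} that for $n\ge5$ the same formula holds for $\Cov_{\mathcal M_q}$ and for every $\Delta$.

\subsection{Main results}
Let $c_Q(f)=\sum_{D\mid(Q,f)}\mu(Q/D)|D|$ be the Ramanujan sum. For functions $\alpha,\beta$ on $\Mnq$, set
\[
\alpha^\sharp(Q)=\frac{\EE\,\alpha(f)c_Q(f)}{\phi(Q)},\qquad
M(\alpha,\beta)=\sum_{\deg Q\le m}c_Q(\Delta)\,\alpha^\sharp(Q)\,\overline{\beta^\sharp(Q)}.
\]
Expansions of this shape are the classical prediction for shifted correlations; see for instance \cite{CM}.

\begin{theorem}\label{thm:main}
Let $\alpha,\beta$ be factorization functions bounded by $1$ on types of degree $n$. For all $q$ and $\Delta$,
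\[
\EE\,\alpha(f)\overline{\beta(f+\Delta)}=M(\alpha,\beta)+O_n(q^{-m/2}).
\]
\end{theorem}

The moduli of degree $j$ contribute $O_n(q^{-j})$ to $M(\alpha,\beta)$, and \eqref{eq:GS} corresponds to $j=1$. Theorem~\ref{thm:main} therefore gives about $n/4$ terms of an expansion in $1/q$. It implies the conjecture for $n\ge6$, and an additional argument settles $n=5$.

\begin{theorem}\label{thm:conj}
Let $n\ge5$ and let $\alpha,\beta$ be as in Theorem~\ref{thm:main}. For all $q$ and $\Delta$,
\[
\Cov_{\mathcal M_q}(\alpha,\beta;n,\Delta)=\frac{(a_{\Delta,q}-1)\hat\alpha_{(n-1,1)}\overline{\hat\beta_{(n-1,1)}}}{q}+O_n(q^{-3/2}),
\]
and the same holds for $\Cov_{\mathcal A_q}$. The formula fails for $n=4$: although $\hat\mu_{(3,1)}=0$, for even $q$ we have
\begin{equation}\label{eq:four}
\sum_{f\in\mathcal M_{4,q}}\mu(f)\mu(f+1)=q^3-q^2.
\end{equation}
\end{theorem}

The proof of Theorem~\ref{thm:main} has three steps.

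We begin by decomposing $\alpha$ and $\beta$ according to representations of symmetric groups. If both Young diagrams have a row of length at least $n/2$, the correlation equals $M(\alpha,\beta)$ exactly. Otherwise one representation contains a vector that is antisymmetric under many disjoint transpositions. We must show that no such vector occurs in the high-degree cohomology of the variety of ordered roots of $f$ and $f+\Delta$.

Next we study this variety at infinity, where the roots fall into clusters. The clusters interact, but they become independent once $\Delta$ is multiplied by a variable residue $u$ modulo $f$. In the enlarged family, an induction shows that each transposition gains one cohomological degree. This step needs no resolution of singularities and no tameness.

Finally we return to $u=1$. Explicit deformations show that this restriction is transversal wherever there are at least $n/2$ non-zero clusters, and the remaining locus is too small to matter.

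Varieties of ordered roots were used for short interval problems by Hast and Matei \cite{HM} and Sawin \cite{Sa}. Controlling an exceptional locus by semiperversity goes back to Katz's appendix to \cite{Ho} and is central in \cite{Sa,SS}. Our enlarged family is a variant of the deformation to the normal cone \cite{Ve}. The geometric arguments are collected in Appendix~\ref{app}.

\subsection{Discussion}
By \eqref{eq:four}, the power of $q$ in Theorem~\ref{thm:mu} is attained when $n=4$. The exponent $3/4$ is also the one obtained in characteristic $2$ for a single function in short intervals \cite[Thm.~1.2]{Sa}. For large $n$ one nevertheless expects the exponent $1/2$, and we do not prove this. Two separate steps stop at $n/2$: there are at most $m$ disjoint transpositions, and Lemma~\ref{lem:trans} needs about $n/2$ distinct roots.

\section{Preliminaries}
\subsection{Functions attached to representations}
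For a representation $\rho$ of $S_a$ and $f\in\mathcal M_{a,q}$, let
\[
F_\rho(f)=\frac1{a!}\sum_{w\in S_a}\chi_\rho(w)\,\#\Big\{x\in\overline{\FF}_q^{\,a}:\ \prod_i(T-x_i)=f,\ x_i^q=x_{w(i)}\Big\},
\]
as in \cite[\S3]{Sa}. This factorization function agrees with $\chi_\rho$ on squarefree types. The trivial and sign representations give $1$ and $(-1)^a\mu$. Induction from a Young subgroup corresponds to Dirichlet convolution with prescribed degrees.

We identify irreducible representations with partitions and write $\rho_1$ for the largest part. The two Jacobi--Trudi identities give the following.
\begin{enumerate}
\item[(J1)] $F_\rho$ is a linear combination of the functions $\one_{A\mid f}$ with $\deg A\le a-\rho_1$.
\item[(J2)] With $k=\rho_1$, the function $F_\rho$ is a signed sum of $O_a(1)$ functions $\sum_{f=f_1\cdots f_k}\mu(f_1)\cdots\mu(f_k)$, in each of which the degrees of the $f_i$ are prescribed.
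\end{enumerate}

\begin{lemma}\label{lem:mult}
If $\rho\vdash a$ and $a,\deg D\le n$, then $\sum_{f\in\mathcal M_{a,q},\,D\mid f}F_\rho(f)=O_n(q^{\rho_1})$.
\end{lemma}
\begin{proof}
The series $\sum_{D\mid f_1\cdots f_k}\prod_i\mu(f_i)z_i^{\deg f_i}$ equals $\prod_{i\le k}(1-qz_i)$ times correction factors at the primes dividing $D$. In degrees at most $n$, these factors have coefficients $O_n(1)$. Now apply (J2).
\end{proof}

Let $\tau$ be a squarefull type of degree $n-a$, meaning that all its exponents are at least $2$. The empty type is allowed. For $\rho\vdash a$, define a function on $\Mnq$ by
\[
\alpha_{\tau,\rho}(f)=\sum_{f=Uf_1,\ U\text{ of type }\tau}F_\rho(f_1).
\]
There are $O_n(q^{(n-a)/2})$ polynomials $U$ of type $\tau$.

\begin{lemma}\label{lem:span}
A factorization function bounded by $1$ is, on $\Mnq$, a linear combination of the $\alpha_{\tau,\rho}$ with coefficients $O_n(1)$.
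\end{lemma}
\begin{proof}
Write $f=Uf_1$ with $U$ squarefull and $f_1$ squarefree and coprime to $U$. If $\deg U<n-a$, then $\alpha_{\tau,\rho}(f)=0$. If $\deg U=n-a$, then $\alpha_{\tau,\rho}(f)$ is $\chi_\rho(f_1)$ when $U$ has type $\tau$, and is $0$ otherwise. So the matrix of values of these functions on types is block triangular, with character tables on the diagonal. It is invertible and does not depend on $q$.
\end{proof}

\subsection{Ramanujan sums}
From the definition, $\sum_{Q\mid G}c_Q(\Delta)=|G|\one_{G\mid\Delta}$. Hence, by the Chinese remainder theorem,
\begin{equation}\label{eq:crt}
\EE\,\one_{A\mid f}\one_{B\mid f+\Delta}=\frac1{|AB|}\sum_{Q\mid(A,B)}c_Q(\Delta)\qquad(\deg A,\deg B\le m).
\end{equation}
The definition also gives, for $|\alpha|\le1$,
\begin{equation}\label{eq:triv}
\sum_{\deg Q=j}|c_Q(\Delta)|\le2^nq^j,\qquad \alpha^\sharp(Q)=O_n(|Q|^{-1})\quad(\deg Q\le n).
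\end{equation}

\subsection{Varieties of roots}\label{sec:var}
Let $U,V$ be monic of degrees $n-a$ and $n-b$. Define $X_{U,V}\subset\A^{a+b}$ by the polynomial identity
\[
V\prod_{j\le b}(T-y_j)=U\prod_{i\le a}(T-x_i)+\Delta .
\]
It is empty unless $(U,V)\mid\Delta$. If $d=n-\deg\lcm(U,V)$ is non-negative, then $\dim X_{U,V}\le d$. Cohomology is taken over $\overline{\FF}_q$ with coefficients in $\overline{\mathbb Q}_\ell$, where $\ell\ne p$. The trace formula reads
\begin{equation}\label{eq:trace}
\sum_{Vg_1=Uf_1+\Delta}F_\rho(f_1)F_\sigma(g_1)=\sum_i(-1)^i\operatorname{tr}\big(\mathrm{Frob}_q,(H^i_c(X_{U,V})\otimes\rho\otimes\sigma)^{S_a\times S_b}\big).
\end{equation}
By Deligne \cite{De}, the eigenvalues on $H^i_c$ have modulus at most $q^{i/2}$.

We bound dimensions using Katz \cite[Thm.~12]{Ka}. If a subscheme of $\A^N$ is cut out by $r$ equations of degree at most $D$, then the sum of its compactly supported Betti numbers is at most
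\begin{equation}\label{eq:katz}
3(D+3)^{N+r}.
\end{equation}
The same bound holds with coefficients in the Artin--Schreier sheaf of a linear form.

\section{Proof of Theorem~\ref{thm:main}}
By Lemma~\ref{lem:span} we may take $\alpha=\alpha_{\tau,\rho}$ and $\beta=\alpha_{\tau',\sigma}$, with $\rho\vdash a$ and $\sigma\vdash b$. These functions are real. Their roles can be exchanged by replacing $\Delta$ with $-\Delta$.

\subsection{An identity}
\begin{lemma}\label{lem:long}
If $\rho_1,\sigma_1\ge h$, then $\EE\,\alpha(f)\beta(f+\Delta)=M(\alpha,\beta)$.
\end{lemma}
\begin{proof}
By (J1) and linearity, it is enough to treat $\alpha=\one_{A\mid f}$ and $\beta=\one_{B\mid f}$ with $\deg A,\deg B\le m$. For $\deg Q\le m$,
\[
\alpha^\sharp(Q)=\frac1{\phi(Q)|A|}\sum_{D\mid Q}\mu(Q/D)\,|(A,D)|=\frac{\one_{Q\mid A}}{|A|}.
\]
The claim is therefore \eqref{eq:crt}.
\end{proof}

\subsection{Estimates}
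\begin{lemma}\label{lem:small}
If $\rho_1<h$, then $M(\alpha,\beta)=O_n(q^{-(m+1)/2})$.
\end{lemma}
\begin{proof}
Let $\deg D\le m$. Apply Lemma~\ref{lem:mult} with $D/(D,U)$ for each $U$ of type $\tau$. Since $\rho_1\le a$, we get
\[
\sum_{f\in\Mnq,\ D\mid f}\alpha(f)\ll_n q^{(n-a)/2+\rho_1}\le q^{(n+\rho_1)/2}\le q^{n-(m+1)/2}.
\]
Hence $\alpha^\sharp(Q)\ll_n q^{-(m+1)/2}$ for $\deg Q\le m$, and \eqref{eq:triv} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:short}
If $\rho_1<h$, then $\sum_{f\in\Mnq}\alpha(f)\beta(f+\Delta)=O_n(q^{n-m/2})$.
\end{proposition}
\begin{proof}
If $\tau$ or $\tau'$ has degree at least $m$, then only $O_n(q^{n-m/2})$ terms are non-zero.

Otherwise, we must sum \eqref{eq:trace} over $U$ of type $\tau$ and $V$ of type $\tau'$, and we always have $d\ge0$. By Theorem~\ref{thm:van} in the appendix, only the degrees $i\le d+h$ contribute. The pair $(U,V)$, with greatest common divisor $G$, therefore contributes
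\[
\ll_n q^{(d+h)/2}=q^{(n+h)/2}\,|G|^{1/2}|UV|^{-1/2}.
\]
It contributes nothing unless $G$ is one of the $O_n(1)$ divisors of $\Delta$. Given $G$, there are $O_n(1)$ choices for the part of $U$ supported on the primes of $G$, and the rest of $U$ is squarefull. So there are $O_n(|U/G|^{1/2})$ choices for $U$, and similarly for $V$. The total is $O_n(q^{(n+h)/2})$.
\end{proof}

\subsection{Conclusion of the proof}
If $\rho_1,\sigma_1\ge h$, use Lemma~\ref{lem:long}. Otherwise we may assume $\rho_1<h$, and then Lemma~\ref{lem:small} and Proposition~\ref{prop:short} show that both the correlation and $M(\alpha,\beta)$ are $O_n(q^{-m/2})$. \qed

\section{Proof of Theorem~\ref{thm:conj}}
\subsection{Degree five}
\begin{lemma}\label{lem:swap}
Let $S_3$ act on a smooth irreducible variety $Y$. Let $g$ be an $S_3$-invariant family of monic polynomials on $Y$, and let $Y'\to Y$ parametrize the orderings of the roots of $g$. If $g$ is squarefree at some fixed point of a transposition, then $S_3$ acts trivially on $H_c^{2\dim Y}(Y')$.
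\end{lemma}
\begin{proof}
The map $Y'\to Y$ is finite and flat, so every irreducible component meets the fibre over the given point. The points of that fibre are smooth on $Y'$ and are fixed by the transposition. The transposition thus preserves every component, and so do its conjugates.
\end{proof}

\begin{proposition}\label{prop:five}
For $n=5$, Theorem~\ref{thm:main} holds with error $O(q^{-3/2})$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:span}, \ref{lem:long} and \ref{lem:small}, it suffices to show that
\[
\sum_f\alpha_{\tau,\rho}(f)\,\alpha_{\tau',\sigma}(f+\Delta)=O(q^{7/2})\qquad\text{when }\min(\rho_1,\sigma_1)\le2 .
\]
If $\tau$ and $\tau'$ are empty, this is Theorem~\ref{thm:five} in the appendix. If one of them has degree at least $3$, or both have degree $2$, then the sum has $O(q^3)$ non-zero terms.

By symmetry, there remains the case $U=(T-z)^2$, $V=1$. The roots $z$ of $\Delta$ contribute $O(q^3)$. For every other $z$ we show that \eqref{eq:trace} is $O(q^{5/2})$.

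Suppose that $\rho\vdash3$ is non-trivial. Fix $x_1=x_2$ with $\Delta(x_1)\ne0$. The rational function $T+\Delta/(U(T-x_1)^2)$ is in lowest terms and has a simple pole at infinity, so it is separable. Hence $U(T-x_1)^2(T-x_3)+\Delta$ is squarefree for general $x_3$. By Lemma~\ref{lem:swap}, $\rho$ does not occur in $H^6_c(X_{U,1})$, which gives the bound.

If $\rho$ is trivial, then $\sigma_1\le2$, and \eqref{eq:trace} is the sum of $F_\sigma(g)$ over $g\equiv\Delta\bmod U$. Expand this condition in Dirichlet characters. The trivial character is handled by Lemma~\ref{lem:mult}. For every other character, $\sum_{g\in\mathcal M_{5,q}}F_\sigma(g)\chi(g)=O(q^{5/2})$ by the Riemann Hypothesis \cite[Lem.~5]{GS}.
\end{proof}

\subsection{Conclusion of the proof}
Let $n\ge5$. By Theorem~\ref{thm:main} and Proposition~\ref{prop:five}, the correlation is $M(\alpha,\beta)+O_n(q^{-3/2})$. The modulus $Q=1$ gives $\EE\alpha\cdot\EE\overline\beta$, and the moduli of degree at least $2$ give $O_n(q^{-2})$ by \eqref{eq:triv}. For $z\in\FF_q$, translation invariance and \cite[Lem.~8]{GS} give
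\[
(q-1)\,\alpha^\sharp(T-z)=q^{1-n}\sum_{f\in\mathcal M_{n-1,q}}\alpha(Tf)-\EE\alpha=\hat\alpha_{(n-1,1)}+O_n(q^{-1}).
\]
Since $\sum_zc_{T-z}(\Delta)=q(a_{\Delta,q}-1)$, the formula for $\Cov_{\mathcal M_q}$ follows. Averaging over the scalar multiples of $\Delta$ gives the formula for $\Cov_{\mathcal A_q}$.

It remains to prove \eqref{eq:four}. Let $q$ be even and $f=T^4+aT^3+bT^2+cT+d$. The cubic resolvent $y^3+by^2+acy+a^2d+c^2$ has the same discriminant as $f$. When this is non-zero, Frobenius permutes the roots of the resolvent with sign $\mu(f)$.

If $a=0$, the resolvent does not involve $d$, and it is separable exactly when $c\ne0$. These $f$ contribute $q^2(q-1)$.

If $a\ne0$, a unique translation of $T$ makes $c=0$. For $k\ne0$, the quadratic resolvent shows that the sign of Frobenius for $y^3+by^2+k$ is $\psi(1+b^3/k)$, where $\psi(x)=(-1)^{\operatorname{Tr}_{\FF_q/\FF_2}x}$. As $(a,d)$ varies, $(k,k')=(a^2d,a^2(d+1))$ runs once over the pairs of distinct elements of $\FF_q$. So these $f$ contribute
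\[
q\sum_b\sum_{\substack{k,k'\ne0\\k\ne k'}}\psi\Big(\frac{b^3}k+\frac{b^3}{k'}\Big)=q\big((q-1)(q-2)+(q-1)(2-q)\big)=0 .
\]
This completes the proof. \qed

\section{Applications}\label{sec:app}
\subsection{Proof of Theorem~\ref{thm:mu}}
For $0\le k\le n$ let $w_k(f)=\sum_{A\mid f,\ \deg A=k}\mu(A)$. On $\Mnq$ we have $\mu=w_n$, so the theorem is a special case of the next lemma. Equations of low degree are used for the same purpose in \cite{GWX}.

\begin{lemma}\label{lem:w}
If $1\le k,l\le n$ and $\max(k,l)>m$, then
\[
\Big|\sum_{f\in\Mnq}w_k(f)w_l(f+\Delta)\Big|\le3\cdot5^{13n}q^{n-m/2}.
\]
\end{lemma}
\begin{proof}
Assume $k>m$. We have $w_k=(-1)^kF_\rho$ for $\rho=\bigwedge^k\mathbb C^n$, whose constituents have first row of length at most $n-k+1\le h$. By Theorem~\ref{thm:van}, only the degrees $i\le n+h$ occur in \eqref{eq:trace}.

It remains to bound the dimensions of the groups in \eqref{eq:trace}. They are the compactly supported cohomology groups of
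\[
\{AA'+\Delta=BB'\},\qquad \deg A=k,\quad\deg B=l,
\]
with coefficients in $\mathcal S(A)\otimes\mathcal S(B)$. Here $\mathcal S$ is the sign local system on squarefree polynomials, extended by zero.

Consider the units $v$ modulo $A$, with the Artin--Schreier sheaf of the coefficient of $T^{k-1}$ in $v$. If $A$ has distinct roots $x_i$, that coefficient is $\sum_i v(x_i)/\frac{dA}{dT}(x_i)$. The cohomology is then $H^1_c(\Gm,\mathcal L_\psi)^{\otimes k}$, a line in degree $k$ on which $S_k$ acts by the sign. If $A$ has a multiple root $x$, then adding $cA/(T-x)$ to $v$ preserves the units and adds $c$ to the coefficient, so the cohomology vanishes. Thus the compactly supported direct image is geometrically $\mathcal S[-k]$.

Parametrize the units by $vv'=1+v''A$, with $\deg v,\deg v'<k$ and $\deg v''<k-1$, and do the same for $B$. This uses at most $8n$ variables and $5n$ equations of degree at most $2$ in all. Now apply \eqref{eq:katz}.
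\end{proof}

\subsection{Proof of Theorem~\ref{thm:lambda}}
The statement is trivial for $q\le4$, so let $q\ge5$. As in \cite{SS}, we use the identity $\Lambda=-\sum_kkw_k$. Lemma~\ref{lem:w} handles the pairs with $\max(k,l)>m$. By \eqref{eq:crt}, the other pairs contribute
\[
q^n\sum_{\deg Q\le m}c_Q(\Delta)\lambda(Q)^2,\qquad\lambda(Q)=-\sum_{Q\mid A,\ \deg A\le m}\frac{\mu(A)\deg A}{|A|}.
\]
We have
\[
\sum_{Q\mid A}\mu(A)z^{\deg A}=\mu(Q)(1-qz)\prod_{P\mid Q}\frac{z^{\deg P}}{1-z^{\deg P}},
\]
and the coefficient of $z^j$ is at most $(q+1)2^j$ in absolute value. Applying $-z\frac{d}{dz}$ at $z=1/q$ gives
\[
\lambda(Q)=\mu(Q)/\phi(Q)+O(3^mq^{-m}).
\]
By \eqref{eq:triv} and $\phi(Q)\ge(q/2)^{\deg Q}$, replacing $\lambda$ by $\mu/\phi$ and then extending the sum to all $Q$ costs $O(10^nq^{n-m})$. Finally, $\sum_Qc_Q(\Delta)\mu(Q)^2/\phi(Q)^2=\mathfrak S_{\Delta,q}$. \qed

\appendix
\section{Vanishing results}\label{app}

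\begin{theorem}\label{thm:van}
In the notation of \S\ref{sec:var}, assume $d\ge0$. If $\rho\vdash a$ and $\rho_1\le h$, then $\rho$ does not occur in $H^i_c(X_{U,V})$ for any $i>d+h$.
\end{theorem}

\begin{theorem}\label{thm:five}
Let $n=5$, and let $\rho,\sigma\vdash5$ with $\rho_1\le2$. Then $\sum_{f\in\mathcal M_{5,q}}F_\rho(f)F_\sigma(f+\Delta)=O(q^{7/2})$.
\end{theorem}

We work over $\Bbbk=\overline{\FF}_q$, omit Tate twists, and write $\omega_Y$ for the dualizing complex of $Y$. We use three standard properties of the perverse $t$-structure \cite[\S4]{BBD}.
\begin{enumerate}
\item[(P1)] If $\dim Y\le d$, then $\omega_Y[-d]\in\pD^{\ge0}$. Direct image under an open immersion preserves $\pD^{\ge w}$. Restriction to a subscheme locally cut out by $c$ equations sends $\pD^{\ge w}$ to $\pD^{\ge w-c}$.
\item[(P2)] If $Y$ is affine and $K\in\pD^{\ge w}$, then $H^i_c(Y,K)=0$ for $i<w$. Hence, for projective $Y$, restriction to a hypersurface section is injective on $H^i(Y,K)$ for $i<w$ and bijective for $i<w-1$.
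\item[(P3)] If $K\in\pD^{\ge w}$ and $\cH^iK$ is its lowest non-zero cohomology sheaf, then $\dim\operatorname{supp}\cH^iK\ge w-i$. Indeed, the map $(\cH^iK)[-i]\to K$ is non-zero.
\end{enumerate}

\subsection{An enlarged family}
Let $S$ be a smooth affine curve with a point $0$, and put $S^\circ=S\setminus\{0\}$. Let $U,V\in\mathcal O(S)[T]$ be monic of degrees $n-a$ and $n-b$. Assume that they are powers of $T$ at $0$, and that their greatest common divisor has degree at most $\gamma$ at each point of $S^\circ$. Let $\delta\in\mathcal O(S)[T]$ specialize to the zero polynomial at $0$ and nowhere else. Put
\[
f=U\prod_{i\le a}(T-x_i),\qquad g=V\prod_{j\le b}(T-y_j),\qquad
N=\{(s,x,y,u):\ g\equiv u\delta\bmod f\}.
\]
Here $s\in S$, and $u$ is a residue modulo $f$, identified with a polynomial of degree $<n$. Since $g=f+(u\delta\bmod f)$, forgetting $y$ is a finite map $N\to S\times\A^a\times\A^n$. Over $s=0$ we have $g=f$.

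The fibres of $N$ over $S^\circ$ have dimension at most $\nu=a+b+\gamma$. To see this, fix $G=(f,\delta)$, for which there are finitely many choices. The conditions $G\mid f$ and $G\mid g$ on $(x,y)$ have codimension
\[
2\deg G-\deg(G,U)-\deg(G,V)\ge\deg G-\gamma,
\]
and $u$ then ranges over a space of dimension $\deg G$.

Let $j\colon N^\circ\to N$ be the inclusion of the part over $S^\circ$, and set
\[
K=Rj_*\omega_{N^\circ}[-\nu-2]\in\pD^{\ge1}.
\]
On the generic fibre $K$ is $\omega[-\nu]$. Up to shift, the formation of $Rj_*\omega$ commutes with pullback by smooth $S$-morphisms.

The family $N$ factors according to clusters of roots. Suppose that at a point over $0$ we have $f=f_1f_2$, with $f_1,f_2$ coprime and $f_2(0)\ne0$. Divide the $x_i$ and $y_j$ accordingly, assigning $U,V$ to the first factor, so that $f=f_1f_2$ and $g=g_1g_2$ nearby. By the Chinese remainder theorem, the map
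\begin{equation}\label{eq:factor}
u\longmapsto(u/g_2\bmod f_1,\ u/g_1\bmod f_2)
\end{equation}
identifies $N$ with $N_1\times_SN_2$ wherever $(f_1,f_2g_2)=(f_2,g_1)=1$. Here $N_1,N_2$ are families of the same kind, $N_2$ has $U=V=1$ and $\gamma=0$, and $\nu=\nu_1+\nu_2$.

Let $2k\le a$, and let $\Gamma\cong(S_2)^k$ be generated by the transpositions of the pairs $(x_{2i-1},x_{2i})$, $i\le k$. A superscript $\sgn$ denotes the summand on which each of these transpositions acts by $-1$.

\begin{proposition}\label{prop:local}
At every $\Gamma$-fixed point $z\in N$, the complex $K_z^{\sgn}$ has no cohomology in degrees $<-(a-k+n)$.
\end{proposition}
\begin{proof}
We induct on $n$, for all choices of the data at once.

The assertion for a given $n$ implies the same vanishing for the nearby cycles $(\Psi K)_z^{\sgn}$ at points over $0$. Indeed, after a finite base change of $S$, the inertia group $I$ acts unipotently, by the local monodromy theorem. The lowest cohomology group of $(\Psi K)_z^{\sgn}$ then has non-zero invariants, and these appear in $K_z=R\Gamma(I,(\Psi K)_z)$. Conversely, by the same formula, vanishing for $\Psi K$ at $z$ implies vanishing for $K$ at $z$.

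Let $L\subset S\times\A^a\times\A^n$ be defined by $x_{2i-1}=x_{2i}$ for $i\le k$, so that $\dim L=a-k+n+1$. Let $G$ be the $\sgn$ summand of the restriction of $K$ to the preimage of $L$. By (P1), $G\in\pD^{\ge1-k}$. Suppose that its lowest cohomology sheaf $\cH^iG$ has $i<-(a-k+n)$. By (P3), the image of its support in $L$ has dimension greater than $\dim L-k$. This is absurd if $k=0$. For $k\ge1$ we show that this image has codimension at least $k$.

First consider a point with $s\ne0$ at which the common value $x$ of some pair is not a root of $\delta U$. Let $f_1$ be the product of the factors $T-x_l$ with $x_l=x$ at this point. Nearby, $f_1$ is coprime to $\delta f/f_1$, so the congruence modulo $f_1$ just determines $u\bmod f_1$. Hence $N$ is locally a product, one factor being the affine space of roots of $f_1$. The transposition of our pair acts only on this smooth factor, so it acts trivially on the stalk of $\omega$. Thus $G$ vanishes at the point. At the remaining points with $s\ne0$, all $k$ pairs lie at roots of $\delta U$, and this has codimension $k$ in $L$.

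Next consider a point with $s=0$ at which $f$ has at least two distinct roots. Then \eqref{eq:factor} applies with $n_1,n_2<n$, and each pair lies in one of the two factors. Gabber's K\"unneth formula for nearby cycles \cite[Thm.~4.7]{Il} gives $\Psi K=\Psi K_1\boxtimes\Psi K_2$, compatibly with $\Gamma$. Since $a-k+n$ is additive, the induction hypothesis shows that $\cH^iG$ vanishes at the point. At the remaining points with $s=0$, all the $x_l$ are equal, and this has codimension $a-k\ge k$ in $L$.
\end{proof}

\subsection{Transversality}
Now take $U,V,\Delta$ as in \S\ref{sec:var} and $S=\A^1$. Apply the construction above to the homogenized polynomials
\[
s^{n-a}U(T/s),\qquad s^{n-b}V(T/s),\qquad\delta=s^n\Delta(T/s),
\]
with $\gamma=\deg(U,V)$. Then $\nu=n+d$. Write $\delta=t\tilde\delta$ with $t=s^{n-\deg\Delta}$. At $s=0$, the polynomial $\tilde\delta$ is a non-zero multiple of $T^{\deg\Delta}$. The subscheme $C=\{u=1\}$ of $N$ is a cone, and its fibre over $s=1$ is $X=X_{U,V}$.

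\begin{lemma}\label{lem:trans}
Let $z\in C$ be a point with $s=0$ at which $f$ has $r$ distinct non-zero roots. Assume that
\begin{enumerate}
\item[(i)] $2r\ge n$, or
\item[(ii)] $2r\ge n-1$, $U=V=1$, and $p\nmid\gcd(n,\deg\Delta)$.
\end{enumerate}
Then there are an \'etale neighbourhood $W\to N$ of $z$ and an $S$-morphism $\pi\colon W\to C$ such that $(\pi,u)\colon W\to C\times\A^n$ is \'etale and $\pi$ is the natural map on $W\times_NC$.
\end{lemma}
\begin{proof}
A \emph{move} is an $S$-morphism $\varphi\colon N\times\A^1\dashrightarrow N$, defined near $(z,0)$, with $\varphi(\cdot,0)=\mathrm{id}$. Its \emph{velocity} is the derivative of $u(\varphi(z,c))$ at $c=0$, an element of $\Bbbk[T]/f$.

It suffices to show that the velocities span $\Bbbk[T]/f$. Indeed, compose $n$ moves with independent velocities to obtain $\varphi\colon N\times\A^n\dashrightarrow N$. The map $(w,c)\mapsto(\varphi(w,c),c)$ is the identity on the fibre $c=0$, so it is \'etale at $(z,0)$ by the fibrewise criterion. Hence $\varphi$ is smooth there, and $W=\varphi^{-1}(C)$ is smooth of relative dimension $n$ over $C$, via $\pi=\varphi$. By the Jacobian criterion, the projection $W\to N$ is \'etale at $(z,0)$. Near that point $W\times_NC$ is therefore the section $C\times\{0\}$ of $\pi$. This section is cut out by $u=1$, so $(\pi,u)$ is \'etale at $(z,0)$.

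Write $f=T^{n_0}\prod_{i\le r}(T-z_i)^{n_i}$ at $z$. We use two kinds of moves.

(a) Replace one coordinate $x_l$ by $x_l'=x_l+c\delta(x_l)$. Put $F=f/(T-x_l)$. Write $g=u\delta+wf$ and $\delta(x_l')=\epsilon\delta(x_l)$, where $w=1$ and $\epsilon=1$ over $s=0$. Modulo $(T-x'_l)F$ we have $f\equiv c\delta(x_l)F\equiv c\epsilon^{-1}\delta F$. So replacing $u$ by $u+c\epsilon^{-1}wF$ completes a move. Its velocity is $f/(T-x_l)$.

(b) Use \eqref{eq:factor} to split off the factor $N_i$ belonging to $z_i$. Since $\tilde\delta$ is invertible modulo $f_i$, we may write $N_i$ as
\begin{equation}\label{eq:cluster}
g_i-f_i=tv,\qquad v=u_i\tilde\delta\bmod f_i,
\end{equation}
and $v(z_i)\ne0$ at $z$. Choose roots $x$ of $f_i$ and $y$ of $g_i$, and put $F=f_i/(T-x)$ and $G=g_i/(T-y)$. On $N_i$ we have
\[
F(y)(G-F)=tJ,\qquad J=\frac{F(y)v-v(y)F}{T-y}.
\]
So adding $cF(y)$ to both $x$ and $y$, and subtracting $cJ$ from $v$, is a move. We leave the other factor fixed.

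If $n_i\ge2$, then $F(y)=0$ at $z$. The velocity is then zero modulo $f/f_i$, and it is a unit times $(T-z_i)^{n_i-2}$ modulo $f_i$. If $n_i=1$, the root moves with speed $1$, and by \eqref{eq:factor} the velocity is $-1/(T-z_i)$ modulo $f/f_i$.

Let $r_1$ be the number of $i\ge1$ with $n_i=1$, and put
\[
R=f\Big/\prod_{i\le r}(T-z_i)^{\min(n_i,2)},\qquad\deg R=n-2r+r_1 .
\]
The velocities from (a), together with those from (b) with $n_i\ge2$, span a space containing all multiples of $R$. The $r_1$ fractions $1/(T-z_i)$ with $n_i=1$ span the polynomials of degree $<r_1$ divided by a fixed denominator coprime to $R$. They therefore span $\Bbbk[T]/R$ if $\deg R\le r_1$. This proves (i).

In case (ii) we have $\deg R\le r_1+1$. If $n_0>0$, then move (a) at the root $0$ lets us replace $R$ by $R/T$, and we finish as before. If $n_0=0$, then $N$ itself has the form \eqref{eq:cluster}, with $v=\tilde\delta$ at $z$. Translating all the roots and dilating all the roots are moves, with velocities $-(\deg\Delta)/T$ and $n-\deg\Delta$. At least one of these is non-zero, and together with the $r_1$ fractions it spans $\Bbbk[T]/R$.
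\end{proof}

\subsection{Proof of Theorem~\ref{thm:van}}
Take $k=\max(a-h,0)$. Then $2k\le a$, $k\le h$ and $\rho_1\le a-k\le h$. By Young's rule, $\rho^{\sgn}\ne0$. It is therefore enough to prove that $H^i_c(X)^{\sgn}=0$ for $i>d+h$.

The group $\Gm$ acts on $N$ by $(s,x,y,u(T))\mapsto(\lambda s,\lambda x,\lambda y,u(T/\lambda))$. Remove the locus where $s,x,y$ all vanish, and let $\iota\colon\overline X\to\overline N$ be the quotient of $C\to N$. Then $\overline X\subset\PP^{a+b}$ is projective, and $X$ is the complement of its hyperplane section $\partial=\{s=0\}$. The scheme $\overline N$ lies in a vector bundle of rank $n$ over $\PP^{a+b}$, and $\overline X$ is its intersection with the section $u=1$.

The complex $K$ is the pullback of $\overline K=Rj_*\omega_{\overline N\setminus\{s=0\}}[-\nu]\in\pD^{\ge0}$. Put
\[
\cK'=\iota^*\overline K[-n],\qquad \cK=\iota^!\overline K[n]=Rj_*\omega_X[-d].
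\]
Both lie in $\pD^{\ge0}$ by (P1). Cup product with the class of the section $u=1$ gives an $S_a\times S_b$-equivariant map $\theta\colon\cK'\to\cK$. At a point covered by Lemma~\ref{lem:trans}, the complex $K$ is locally pulled back along a smooth retraction onto $C$. So $\theta$ is an isomorphism there, by relative purity.

The points of $\partial$ with $r\le h-1$ form a closed set of dimension at most $h-2$. The restriction to $\partial$ of the cone of $\theta$ is supported on this set, and it lies in $\pD^{\ge-2}$. By (P3), it has no cohomology sheaves in degrees $<-h$. For $i<-h$ we thus obtain, using (P2),
\[
H^i(\overline X,\cK')\cong H^i(\partial,\cK')\twoheadrightarrow H^i(\partial,\cK)\cong H^i(\overline X,\cK)=H_c^{d-i}(X)^\vee .
\]

The fixed locus $\overline X^\Gamma$ is cut out by $k$ hyperplanes. Since $i<-k$, (P1) and (P2) show that $H^i(\overline X,\cK')$ injects into $H^i(\overline X^\Gamma,\cK')$. By Proposition~\ref{prop:local}, the $\sgn$ summand of $\cK'|_{\overline X^\Gamma}$ has no cohomology sheaves in degrees $<-(a-k)$. As $i<-h\le-(a-k)$, we conclude that $H^i(\overline X,\cK')^{\sgn}=0$, and hence $H_c^{d-i}(X)^{\sgn}=0$. \qed

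\subsection{Proof of Theorem~\ref{thm:five}}
For $c\in\FF_q^\times$ put $\Sigma(c)=\sum_{f\in\mathcal M_{5,q}}F_\rho(f)F_\sigma(f+c\Delta)$. The theorem follows at once from the next two lemmas.

\begin{lemma}\label{lem:const}
We have $\Sigma(c)=\Sigma(1)+O(q^{7/2})$.
\end{lemma}
\begin{proof}
If $p=5$ and $\Delta$ is constant, then rescaling $T$ by $c^{1/5}$ gives $\Sigma(c)=\Sigma(1)$. In all other cases, Lemma~\ref{lem:trans}(ii) applies to every shift $c\Delta$, outside the finite set $B\subset\partial$ where $r=1$.

Let $X_c$ and $\cK_c$ be the variety $X$ and the complex $\cK$ for the shift $c\Delta$, with $U=V=1$. They correspond to the section $u=c$ of $\overline N$, whose boundary $\partial$ does not depend on $c$. Let $\mathcal G$ be the restriction of $\overline K[-5]$ to
\[
\partial\times\Gm=\{s=0,\ u=c\in\Gm\}.
\]
By Lemma~\ref{lem:trans}, away from $B$ this complex is \'etale locally constant in the variable $c$, and its fibre at $c$ is $\cK_c|_\partial$.

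Choose an $S_5\times S_5$-invariant hypersurface $H$ over $\FF_q$ that avoids $B$. The groups $H^{-3}(\partial\cap H,\cK_c)$ are the stalks of a lisse sheaf $\mathcal R$ on $\Gm$, defined over $\FF_q$. By (P1) and (P2),
\[
\mathcal R_c\cong H^{-3}(\partial,\cK_c)\cong H^8_c(X_c)^\vee ,
\]
compatibly with Frobenius up to a fixed Tate twist. By Theorem~\ref{thm:van}, $\Sigma(c)$ is the contribution of $H^8_c(X_c)$ to \eqref{eq:trace}, plus $O(q^{7/2})$. So it suffices to prove that $\mathcal R$ has unipotent geometric monodromy. For then the Frobenius eigenvalues on each isotypic part of $\mathcal R_c$ do not depend on $c\in\FF_q^\times$.

Let $Y$ be a general hyperplane section of $\partial\cap H$. By (P2), $\mathcal R_c$ injects into $H^{-3}(Y,\cK_c)$. Stratify $\partial$ by the pattern of equalities among the $x_i$, the $y_j$ and $0$. A stratum has dimension $r-1$, and its closure meets $B$. Hence $Y$ meets only strata with $r\ge3$, and it meets those with $r=3$ in finitely many points. We lift each stratum $Z$ to the cone by setting one non-zero root equal to $1$. There are two cases.

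\emph{All roots have multiplicity at most two.} Factor $N$ completely by \eqref{eq:factor}. A factor of degree $1$ is smooth over $S$. For a factor of degree $2$, write $u=u_0+u_1(T-x_1)$, with $u_0\ne0$. Its first equation is
\[
(x_1-y_1)(x_1-y_2)=u_0\delta(x_1).
\]
Its second equation says that $x_1+x_2-y_1-y_2$ equals the divided difference of $u\delta$ at $x_1,x_2$. Along $s=0$ this determines $x_2$ \'etale locally. So the factor maps smoothly to $\{\xi\xi'=\delta(x_1)\}$ by $\xi=(x_1-y_1)/u_0$, $\xi'=x_1-y_2$. On $Z\times\Gm$ we have $\xi=\xi'=0$, so these maps do not involve $c$. Hence $\mathcal G|_{Z\times\Gm}$ is pulled back from $Z$, and the groups $H^i_c(Z\cap Y,\cK_c)$ form constant sheaves.

\emph{There is a triple root.} Here $f=(T-1)^3(T-z_2)(T-z_3)$ on $Z$. In the cubic factor \eqref{eq:cluster}, put
\[
\xi_j=x_1-y_j,\qquad \zeta=x_2-x_1,\qquad v=v_0+v_1(T-x_1)+v_2(T-x_1)(T-x_2).
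\]
The coefficient of $T^2$ determines $x_3$, and the other two equations are
\[
\xi_1\xi_2\xi_3=tv_0,\qquad \Theta:=\zeta^{-1}\Big(\prod_j(\xi_j+\zeta)-\prod_j\xi_j\Big)=tv_1 .
\]
With $\kappa=v_1/v_0$, the second becomes $\Theta=\kappa\xi_1\xi_2\xi_3$. Multiplying $\xi_1$ and $v_0$ by $(1+\kappa\zeta)/(1-\kappa\xi_1)$ is a change of coordinates along $\xi=\zeta=0$. It turns the equations into $\xi_1\xi_2\xi_3=tv_0$ and $\Theta=0$, which do not involve $x_1$, $\kappa$ or $v_2$.

Consequently $\cH^{-3}\mathcal G|_{Z\times\Gm}$ is the pullback of a sheaf $\mathcal N$ on $\Gm$ under
\[
v_0=\frac{c\,\tilde\delta(1)}{(1-z_2)(1-z_3)}.
\]
For fixed $c$, this map $Z\to\Gm$ is smooth and surjective with connected fibres. So $H^0(Z,\cH^{-3}\cK_c)=H^0(\Gm,\mathcal N)$. The germ of a class in $H^{-3}(\partial,\cK_c)$ at a point of $Z\cap Y$ comes from this fixed space. Thus the image of $\mathcal R$ in the stalks at these finitely many points has trivial monodromy.

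By the first case and excision, the kernel of the map from $\mathcal R$ to these stalks has unipotent monodromy. Therefore so does $\mathcal R$.
\end{proof}

\begin{lemma}\label{lem:nonmonic}
We have $\sum_{c\in\FF_q^\times}\Sigma(c)=O(q^{9/2})$.
\end{lemma}
\begin{proof}
Let $\mathcal F_\rho$ be the sheaf on $\operatorname{Sym}^5\PP^1$ obtained by tensoring the direct image of the constant sheaf on $(\PP^1)^5$ with $\rho$ and taking $S_5$-invariants. We use the same notation in other degrees. The sum in question equals $\sum_{f\in\mathcal A_{5,q}}F_\rho(f)F_\sigma(f+\Delta)$, so it is computed by the groups
\[
H^i(\Delta)=H^i_c\big(\{\deg f=5\},\ \mathcal F_\rho(f)\otimes\mathcal F_\sigma(f+\Delta)\big).
\]
They have bounded dimension by \eqref{eq:katz}. They vanish for $i>10$, by Theorem~\ref{thm:van} applied to each value of the leading coefficient. It remains to show that $H^{10}(\Delta)$ has weights at most $9$.

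For constant $\Delta$, this follows from the theorem of Gorodetsky and Sawin. Indeed $\EE F_\rho=0$ and $\rho\ne(4,1)$, so \eqref{eq:GS} bounds the sum by $O(q^{9/2})$, and it does so over every extension of $\FF_q$.

For general $\Delta$, extend the field and translate $T$ so that $\Delta(0)\ne0$. Give $\PP^6\times\A^1$ the coordinates $((f:t),\lambda)$, where $f=\sum_{i\le5}f_iT^i$, and put $g=f+t\Delta(\lambda T)$. Extend $\mathcal F_\rho(f)\otimes\mathcal F_\sigma(g)$ by zero from $\{tf_5\ne0\}$. Over $\lambda\ne0$, this family is trivialized by rescaling $T$. Its vanishing cycles $\Phi$ at $\lambda=0$ give a Frobenius-equivariant exact sequence
\[
H^{10}(\Delta(0))\longrightarrow H^{10}(\Delta)\longrightarrow H^{10}(\PP^6,\Phi).
\]
We show that the last group vanishes. We have $\Phi[6]\in\pD^{\le0}$ by \cite[Cor.~4.6]{Il}, so subvarieties of dimension at most $3$ contribute nothing in degree $10$.

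Let $Z=\{f_5=f_4=0\}$. Away from $Z$, the complex $\Phi$ vanishes at the following points.
\begin{itemize}
\item Points where $f$ or $g$ is squarefree. One factor is lisse there. The other factor and the divisor $tf_5=0$ do not depend on $\lambda$ in the coordinates $(f:t)$ or $(g:t)$.
\item Points with $tf_5\ne0$ where each of $f,g$ has one double root and three simple roots. The two double roots are distinct. So the two local quadratic factors define a map to $\A^2\times\A^2$ that is smooth on the fibres, and the sheaf is locally pulled back along it.
\item Points with $t=0$ and $f_5\ne0$ where $f$ has one double root and three simple roots. On the cover that orders the roots, $t$ is a unit times $(y_1-x_1)(y_1-x_2)$. This cover is smooth over the $\lambda$-line, and $t=0$ is a relative normal crossings divisor.
\end{itemize}
The other points outside $Z$ form a set of dimension at most $3$. For $t=0$ this is clear. For $t=1$, one of the two polynomials, say $f$, lies in a $4$-dimensional cone, and $f+\Delta(0)$ has a multiple root. If $df/dT\ne0$, the latter holds for only finitely many scalar multiples of $f$. The $f$ with $df/dT=0$ form a space of dimension at most $3$.

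It is therefore enough to show that $H^8_c(Z^\circ,\cH^2\Phi)=0$ for a small dense open set $Z^\circ\subset Z$. On $Z^\circ$ we take $t=1$, and $f,g$ are squarefree cubics. Put $T'=1/T$ and regard $f$, $g$ and $\Delta(\lambda T)$ as binary quintics in the coordinate $T'$. On an \'etale neighbourhood of $Z^\circ$ we can factor $f=f_\infty f^\circ$ and $g=g_\infty g^\circ$, where $f_\infty,g_\infty$ are monic quadratics that reduce to $T'^2$. Then
\[
g_\infty\equiv u\,\Delta(\lambda T)\bmod f_\infty,\qquad u=1/g^\circ\bmod f_\infty .
\]
On $Z^\circ$ we have $u=1/(f_3+f_2T')\bmod T'^2$. Hence the map $(f_\infty,u,\lambda)$ is smooth along $Z^\circ$, and it determines $g_\infty$.

Restrict $\rho$ and $\sigma$ to $S_2\times S_3$. Vanishing cycles commute with smooth pullback and with tensoring by a lisse sheaf. So $\cH^2\Phi|_{Z^\circ}$ is a direct sum of sheaves
\[
u^*\mathcal E\otimes\mathcal F_{\rho'}(f^\circ)\otimes\mathcal F_{\sigma'}(g^\circ),\qquad\rho',\sigma'\vdash3,
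\]
where $\mathcal E$ is a sheaf on $\A^2$. Each $\rho'$ is non-trivial, because $\rho_1\le2$.

A fibre of $u$ fixes $f_3$ and $f_2$. Ordering the roots of the cubic $f$ on such a fibre gives a dense open subset of the plane $x_1+x_2+x_3=-f_2/f_3$. For general $(f_3,f_2)$, this plane contains a point with $x_1=x_2\ne x_3$ at which $f+\Delta(0)$ is squarefree, by the scaling argument above. By Lemma~\ref{lem:swap}, $H^4_c$ of the general fibre with coefficients in $\mathcal F_{\rho'}\otimes\mathcal F_{\sigma'}$ is zero. The Leray spectral sequence now gives $H^8_c(Z^\circ,\cH^2\Phi)=0$.
\end{proof}

\end{document}
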